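\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\grad}[1]{{\nabla\cdot{#1}\cdot\nabla}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\Q}{{\mathcal Q}}

\begin{document}

\title{The Gidas--Spruck theorem for divergence type elliptic equations\\
with scale invariant measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation $-\grad{a}u=u^p$, $p>1$, in $\R^N$ $(N\ge3)$ and in cones, where the matrix $a$ is uniformly elliptic, measurable and homogeneous of degree zero. We determine exactly when the Liouville theorem of Gidas and Spruck holds in this class: there is no positive solution in $\R^N$, whatever the matrix, if and only if $p<\frac{N+2}{N-2}$ and $(N-3)p\le N-1$. No condition at infinity is imposed. Thus the Sobolev exponent remains critical for $N=3,4$, and is replaced by $\frac{N-1}{N-3}$ for $N\ge5$. For the Dirichlet problem in a Lipschitz cone the second threshold becomes $1+\frac2{N-3+\gamma}$, where $\gamma$ measures the decay of the Green function at the lateral boundary. We show that this value is sharp in half--spaces for $N\ge4$ and $\gamma\ge1$.
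\end{abstract}

\section{Introduction}

This paper concerns positive solutions of the problem
\begin{equation}\label{*}
-\grad{a}u=u^p\quad\mbox{in }\C,\qquad u=0\quad\mbox{on }\partial\C,
\end{equation}
in a cone $\C=\{r\omega:r>0,\ \omega\in\Omega\}\subset\R^N$, $N\ge3$, where $p>1$ and $\Omega$ is a subdomain of $S^{N-1}$. For $\Omega=S^{N-1}$ we put $\C=\R^N$, and there is no boundary condition. All matrices $a$ below are symmetric, Borel measurable, and satisfy $\nu^{-1}I\le a(x)\le\nu I$ for some $\nu\ge1$.

The Laplacian in $\R^N$ has two critical exponents. Positive supersolutions exist exactly when $p>\frac N{N-2}$. Positive solutions, by the theorem of Gidas and Spruck \cite{GS1}, exist exactly when
$$p\ge p_S:=\frac{N+2}{N-2}.$$
Much is known about the first exponent for rough coefficients. In $\R^N$ it does not depend on $a$ \cite{KLS}. In cones it was computed for the Laplacian in \cite{BL,BCN}, and its dependence on a measurable matrix was studied by Kondratiev, Liskevich and Moroz \cite{KLM}.

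The second exponent is fragile, as is pointed out in \cite{KLM} on the basis of an example from \cite{Toland}. Indeed, for any $p>\frac N{N-2}$ the function $u=(1+r^2)^{-1/(p-1)}$ solves \eqref{*} in $\R^N$ with $a=\sigma(r)I$, where
$$\sigma(r)=\frac1{r^{N-1}|u'(r)|}\int_0^ru^ps^{N-1}\,ds$$
lies between two positive constants. This matrix has a preferred length scale, and we ask whether that is the only way in which the Gidas--Spruck theorem can fail. Call $a$ {\em scale invariant} if $a(\lambda x)=a(x)$ for all $\lambda>0$. For such matrices \eqref{*} has the same dilation symmetry and the same Pohozaev identity as the model equation. On the other hand, the classical proofs \cite{GS1,BVV,CL} differentiate the equation in all directions or reflect the solution, and in general neither is now possible.

By a {\em positive solution} of \eqref{*} we mean a function $u>0$ in $L^p_{loc}(\C)$ such that $\zeta u\in H^1_0(\C)$ for every $\zeta\in C_c^\infty(\R^N)$ and
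$$\int_\C\nabla u\cdot a\cdot\nabla\varphi\,dx=\int_\C u^p\varphi\,dx\quad\mbox{for all }\varphi\in C_c^\infty(\C).$$
Nothing is assumed about $u$ at infinity.

We begin with the case in which one reflection, the inversion at the vertex, is still available. It includes all scale invariant scalar conductivities.

\begin{theorem}\label{model}
Let $\Omega\subseteq S^{N-1}$ be any domain. Let $a$ be scale invariant, and suppose that $x$ is an eigenvector of $a(x)$ for every $x\ne0$. Then \eqref{*} has no positive solutions for $1<p<p_S$.
\end{theorem}

This is a direct application of the method of moving spheres \cite{LZ}, in the integral form used in \cite{Terracini}. For Liouville theorems for the Laplacian in half--spaces and cones see \cite{GS2,CLZ,DSS,DFP}.

For general matrices the answer is different, and involves the boundary behaviour of the linear equation. Let $G$ be the Green function of $-\grad{a}$ in $\C$, let $\delta(x)={\rm dist}(x,\partial\C)$, and fix $\omega_0\in\Omega$. We call $\gamma$ a {\em boundary exponent} of $a$ if, for some $c>0$,
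\begin{equation}\label{gamma}
G(R\omega_0,y)\ge cR^{2-N}\Big(\frac{\delta(y)}R\Big)^\gamma
\quad\mbox{for all $R>0$ and $y\in\C$ with $2R<|y|<4R$.}
\end{equation}
If $\Omega$ is a Lipschitz domain, a Harnack chain shows that every matrix has a boundary exponent. For the Laplacian and smooth $\Omega$ one can take $\gamma=1$. For $\C=\R^N$ we put $\gamma=0$ and $\delta^\gamma\equiv1$; then \eqref{gamma} holds by \cite{LSW}.

\begin{theorem}\label{example}
Let $N\ge4$. Let either $\C=\R^N$ and $\gamma=0$, or $\C$ be a half--space and $\gamma\ge1$. If
$$1+\frac2{N-3+\gamma}<p<\frac{N+1}{N-3},$$
then there is a scale invariant matrix $a$, smooth outside a line and with boundary exponent $\gamma$, for which \eqref{*} has a bounded positive solution.
\end{theorem}

Note that $p_S<\frac{N+1}{N-3}$. Since $\gamma$ may be large, the half--space theorem of \cite{GS2} fails in the scale invariant class for every $p\in(1,p_S]$ when $N\ge4$. The solutions we construct are concentrated along a helix.

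The next theorem shows that the lower bound on $p$ cannot be decreased. It needs only a one--sided substitute for scale invariance,
\begin{equation}\label{mono}
a(\lambda x)\le\lambda^\kappa a(x)\quad\mbox{for all $\lambda\ge1$ and $x\in\C$,}
\end{equation}
with some $\kappa\ge0$. No regularity in the angular variables is required.

\begin{theorem}\label{liouville}
Let $\C=\R^N$, or let $\Omega$ be a Lipschitz domain. Let $a$ satisfy \eqref{mono} and have boundary exponent $\gamma$. If
$$1<p<\frac{N+2-\kappa}{N-2+\kappa}\qquad\mbox{and}\qquad(N-3+\gamma)(p-1)<2,$$
then \eqref{*} has no positive solutions. For $\C=\R^N$ equality is allowed in the second condition.
\end{theorem}

Together these theorems give our main result, a complete answer in the whole space.

\begin{theorem}\label{main}
Let $N\ge3$ and $p>1$. The following statements are equivalent:
\begin{enumerate}
\item[$(i)$] for every scale invariant matrix $a$ the equation $-\grad{a}u=u^p$ has no positive solutions in $\R^N$;
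\item[$(ii)$] either $N\le4$ and $p<\frac{N+2}{N-2}$, or $N\ge5$ and $p\le\frac{N-1}{N-3}$.
\end{enumerate}
The equivalence also holds if only bounded solutions are considered in $(i)$.
\end{theorem}

\begin{remark}
The closest earlier argument is the method of Serrin and Zou \cite{SZ} and Souplet \cite{Souplet} for systems, see also \cite{QS}. It combines the Pohozaev identity with the $L^p$ bound for supersolutions, and we borrow this strategy. The restrictions $N\le4$ and $p<\frac{N-1}{N-3}$ arise there as limits of the method, and for the Lane--Emden system their removal has recently been announced in \cite{OAI}. Theorem \ref{main} shows that for measurable coefficients they mark the true threshold, already for one equation.

The proof in \cite{Souplet} uses $W^{2,q}$ estimates and a growth assumption, which is then removed with the help of translation invariance \cite{PQS}. Neither tool is available here. Instead we construct a cut--off function which varies only where $u$ is not too large. At $p=\frac{N-1}{N-3}$ this function has to wind around the set where $u$ concentrates, and the main point is that this set contains no long chains.
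\end{remark}

Section 2 collects local estimates and a Pohozaev inequality. Theorem \ref{model} is proved in Section 3 and Theorem \ref{example} in Section 4. In Section 5 we prove Theorems \ref{liouville} and \ref{main} and indicate the cases left open.

\section{Framework and auxiliary facts}

We set
$$\alpha=\frac2{p-1},\qquad m=\alpha(p+1)=2\alpha+2.$$
The conditions $p<p_S$, $m>N$ and $\alpha>\frac{N-2}2$ are equivalent. If $u$ solves \eqref{*}, then $u_R(x)=R^\alpha u(Rx)$ solves \eqref{*} with the matrix $a(Rx)$. This matrix satisfies the ellipticity bounds, \eqref{gamma} and \eqref{mono} with the same constants as $a$. In Sections 2 and 5, the letters $c,C$ stand for positive numbers depending only on these constants, on $N$, $p$, $\Omega$, $\omega_0$, and on fixed exponents. Balls $B_\rho$ are centred at the origin. For a cube $Q$ we write $2Q$ and $3Q$ for its concentric dilates.

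\paragraph{Local estimates.}
The following form of Moser's estimate is \cite[Theorem 4.1]{HL}, after scaling and covering.

\begin{lemma}\label{moser}
Let $Q$ be a cube of side $h$, let $s>N/2$ and $q>0$. Let $0\le v\in H^1(3Q)$ satisfy $-\grad{a}v\le Vv$, where $V\ge0$ and $h^{2s-N}\int_{3Q}V^s\le1$. Then
$$\sup_{2Q}v\le C\Big(h^{-N}\int_{3Q}v^q\Big)^{1/q}.$$
\end{lemma}

For the rest of this section let $u$ be a positive solution of \eqref{*} with $p<p_S$. Every function in $H^1_0(\C)$ with bounded support is then an admissible test function. We extend $u$ by zero and $a$ by $I$ outside $\C$. Testing with $\varphi\min\{ju,1\}$ and letting $j\to\infty$ gives $-\grad{a}u\le u^p$ in $\R^N$. By the Sobolev inequality $u^{p-1}\in L^s_{loc}(\R^N)$ for some $s>N/2$. Hence $u$ is locally bounded in $\R^N$, and it is continuous in $\C$ by the De Giorgi--Nash theorem.

\begin{lemma}\label{mass}
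{\sf (Mass Bound)}
There is a cube $Q_0\Subset\C$, depending only on $\Omega$ and $\omega_0$, such that $\inf_{Q_0}u\le C$. If \eqref{gamma} holds, then also
$$\int_{2<|x|<4}u^p\delta^\gamma\le C_0,$$
with $C_0$ independent of $u$.
\end{lemma}

\begin{proof}
Comparison on an exhaustion of $\C$ gives $u(x)\ge\int G(x,y)u^p(y)\,dy$. Take a small cube $Q_0$ centred at $\omega_0$, with $3Q_0\Subset\C\cap B_2$. By the lower bound for Green functions near the diagonal \cite{GW}, we may assume that $G\ge c$ on $Q_0\times Q_0$. Thus $\inf_{Q_0}u\ge c(\inf_{Q_0}u)^p$, which proves the first claim. For $x\in Q_0$ and $2<|y|<4$, the Harnack inequality and \eqref{gamma} give $G(x,y)\ge cG(\omega_0,y)\ge c\,\delta(y)^\gamma$. This proves the second claim.
\end{proof}

\paragraph{Pohozaev inequality.}
It will be important that the function $\eta$ in the next lemma need not be radial.

\begin{lemma}\label{poho}
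Assume \eqref{mono}. For every Lipschitz function $\eta\ge0$ with compact support in $\R^N$,
$$\Big(\frac{2N}{p+1}-(N-2+\kappa)\Big)\int\eta u^{p+1}\le C\int|\nabla\eta|\,|x|\Big(|\nabla u|^2+u^{p+1}+\frac{u^2}{|x|^2}\Big).$$
\end{lemma}

\begin{proof}
By mollification we may take $\eta$ smooth. For small $s>0$ the map $\Phi_s(x)=(1+s\eta(x))x$ is a diffeomorphism of $\R^N$ which preserves $\C$. Put $u^s=u\circ\Phi_s^{-1}$. Then $u^s-u\in H^1_0(\C)$ has bounded support. Let $\mathcal E(v)$ be the integral of $\nabla v\cdot a\cdot\nabla v$ over a large fixed ball. By convexity and the equation,
$$\mathcal E(u^s)-\mathcal E(u)\ge2\int u^p(u^s-u).$$
Since $(u^s-u)/s\to-\eta\,x\cdot\nabla u$ in $L^2$, we obtain
$$\liminf_{s\downarrow0}\frac{\mathcal E(u^s)-\mathcal E(u)}s\ge\frac2{p+1}\int(N\eta+x\cdot\nabla\eta)u^{p+1}.$$
For an upper bound we change variables in $\mathcal E(u^s)$. We have $a\circ\Phi_s\le(1+s\eta)^\kappa a$ and
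\begin{gather*}
\det D\Phi_s=1+s(N\eta+x\cdot\nabla\eta)+O(s^2),\\
(\nabla u^s)\circ\Phi_s=\nabla u-s\big(\eta\nabla u+(x\cdot\nabla u)\nabla\eta\big)+O(s^2|\nabla u|).
\end{gather*}
Therefore
$$\limsup_{s\downarrow0}\frac{\mathcal E(u^s)-\mathcal E(u)}s\le(N-2+\kappa)\int\eta\,\nabla u\cdot a\cdot\nabla u+C\int|\nabla\eta|\,|x|\,|\nabla u|^2.$$
Finally, testing \eqref{*} with $\eta u$ gives $\int\eta\,\nabla u\cdot a\cdot\nabla u=\int\eta u^{p+1}-\int u\,\nabla u\cdot a\cdot\nabla\eta$. The lemma follows from these three relations.
\end{proof}

\section{Proof of Theorem \ref{model}}

Suppose that $u$ is a positive solution. By assumption, in polar coordinates
$$\nabla u\cdot a\cdot\nabla\varphi=\sigma(\omega)u_r\varphi_r+r^{-2}\nabla_\omega u\cdot a(\omega)\cdot\nabla_\omega\varphi,\qquad\nu^{-1}\le\sigma\le\nu.$$
Put $k=\frac{N-2}2$, $t=\log r$, $v=r^ku$ and $\tau=N-k(p+1)>0$. On the cylinder $\R\times\Omega$ the equation becomes
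$$\mathcal B(v,\psi):=\int\big(\sigma v_t\psi_t+k^2\sigma v\psi+\nabla_\omega v\cdot a\cdot\nabla_\omega\psi\big)=\int e^{\tau t}v^p\psi.$$
The form $\mathcal B$ is invariant under reflections in $t$, and $\mathcal B(\psi,\psi)\ge c\|\psi\|_{2N/(N-2)}^2$. Let $V=e^{\tau t}v^{p-1}=r^2u^{p-1}$. As $t\to-\infty$ we have $v=O(e^{kt})$ and $V=O(e^{2t})$.

For $\lambda\in\R$ put $v^\lambda(t,\omega)=v(2\lambda-t,\omega)$ and $w_\lambda=(v-v^\lambda)^+1_{\{t<\lambda\}}$. Let $\eta(t)$ increase linearly from $0$ at $t=-j-1$ to $1$ at $t=-j$, and be constant elsewhere. We test the equations for $v$ and $v^\lambda$ with $\eta^2w_\lambda$. Since $\tau>0$ and $w_\lambda\le v$,
$$\mathcal B(\eta w_\lambda,\eta w_\lambda)\le p\int Vw_\lambda^2+C\int_{-j-1<t<-j}v^2.$$
Letting $j\to\infty$ and using H\"older's inequality, we find $c_*>0$, independent of $\lambda$, such that
\begin{equation}\label{alt}
\mbox{either}\quad w_\lambda=0\qquad\mbox{or}\qquad\int_{\{w_\lambda>0\}}V^{N/2}\ge c_*.
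\end{equation}
In particular $w_\lambda=0$ for $\lambda$ near $-\infty$.

Suppose that $\lambda_0=\inf\{\lambda:w_\lambda\ne0\}$ is finite. In $\{t<\lambda_0\}$ the function $v^{\lambda_0}-v$ is nonnegative and solves a linear equation with a strictly positive right--hand side. By the weak Harnack inequality it is positive there. Hence $1_{\{w_\lambda>0\}}\to0$ almost everywhere as $\lambda\downarrow\lambda_0$. By dominated convergence this contradicts \eqref{alt}.

Thus $w_\lambda=0$ for all $\lambda$, so $v$ is nondecreasing in $t$. This means that $u_R\ge R^{\alpha-k}u$ for $R\ge1$. As $\alpha>k$, this contradicts the bound $\inf_{Q_0}u_R\le C$ of Lemma \ref{mass}.
\qed

\section{Proof of Theorem \ref{example}}Put $n=N-1\ge3$ and write $x=(y,z)\in\R^n\times\R$. We take $\C=K\times\R$, where $K=\R^n$ or $K=\{y_n>0\}$, and set $\Sigma=K\cap S^{n-1}$. The assumptions on $p$ read
\begin{equation}\label{range}
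\alpha<n-2+\gamma,\qquad p+1<2^*:=\frac{2n}{n-2}.
\end{equation}
We look for a solution invariant under a screw motion. Such a function solves an equation in $K$ which is no longer scale invariant, because the pitch of the screw fixes a length. The matrix will depend on a small parameter $\epsilon>0$, and in this section $c,C$ are independent of $\epsilon$.

\paragraph{The matrix.}
Here $(r,\omega)$ are the polar coordinates of $y$. Let $R_\theta$ be the rotation through the angle $\theta$ in the $(y_1,y_2)$ plane, and let $\partial_\theta=y_1\partial_2-y_2\partial_1$. Where $(\omega_1,\omega_2)\ne0$, we use the polar angle $\theta$ in this plane and $\xi=(\omega_3,\dots,\omega_n)$ as coordinates on $S^{n-1}$. By $\nabla'$ we denote the component of $\nabla_\omega$ orthogonal to $\partial_\theta$; it involves only derivatives in $\xi$.

Fix a smooth function $\chi(\xi)$ with values in $[0,1]$, compactly supported in $\{|\xi|<1,\ \omega_n>0\}$ and equal to $1$ on a ball $B$. If $K=\R^n$, put $\sigma=1$. Otherwise choose $\sigma>0$ so that
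\begin{equation}\label{sigma}
\min_{0\ne\Psi\in H^1_0(\Sigma)}\frac{\int_\Sigma|\nabla_\omega\Psi|^2}{\int_\Sigma\sigma(1-\chi)\Psi^2}=\gamma(\gamma+n-2).
\end{equation}
Define $a$ by
\begin{equation}\label{matrix}
\begin{split}
\nabla u\cdot a\cdot\nabla u={}&(1-\chi)\Big(\sigma u_r^2+\frac{|\nabla_\omega u|^2}{r^2}+u_z^2\Big)\\
&+\chi\Big(\epsilon^2u_r^2+\frac{|\nabla'u|^2}{r^2}+\Big(\frac{u_\theta}r+u_z\Big)^2+\epsilon^2u_z^2\Big).
\end{split}
\end{equation}
For each $\epsilon>0$ this matrix is uniformly elliptic, scale invariant and smooth outside the line $y=0$. The form \eqref{matrix} is invariant under $R_\theta$ and under translations in $z$. On functions independent of $\theta$ and $z$ the operator $-\grad{a}$ acts as
$$\mathcal L=-s(\xi)\Big(\partial_r^2+\frac{n-1}r\partial_r\Big)-\frac1{r^2}\Delta_\omega,\qquad s=\sigma(1-\chi)+\epsilon^2\chi.$$

Let us check \eqref{gamma} when $\C$ is a half--space. Let $\Psi>0$ be the principal Dirichlet eigenfunction of $-\Delta_\omega\Psi=\gamma'(\gamma'+n-2)s\Psi$ in $\Sigma$, where $\gamma'>0$. It does not depend on $\theta$, and $\gamma'\le\gamma$ by \eqref{sigma}. Then $r^{\gamma'}\Psi$ is a positive solution of the linear equation in $\C$ which vanishes on $\partial\C$. By the Hopf lemma and since $\gamma\ge1$,
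$$r^{\gamma'}\Psi\ge cr^{\gamma-1}y_n\ge cy_n^\gamma\quad\mbox{for }|x|<4.$$
The boundary Harnack principle \cite{CFMS} says that two positive solutions vanishing on a portion of a Lipschitz boundary are comparable near that portion. This gives \eqref{gamma} for $R=1$, with a constant which may depend on $\epsilon$, and then for all $R$ by scaling.

\paragraph{The reduced problem.}
If $u(y,z)=U(R_{-z}y)$, then $u_z=-u_\theta$, and \eqref{matrix} turns into
\begin{equation}\label{reduced}
\begin{split}
e(U)={}&(1-\chi)\Big(\sigma U_r^2+\frac{|\nabla_\omega U|^2}{r^2}+U_\theta^2\Big)\\
&+\chi\Big(\epsilon^2U_r^2+\frac{|\nabla'U|^2}{r^2}+\big((r^{-1}-1)^2+\epsilon^2\big)U_\theta^2\Big).
\end{split}
\end{equation}
Where $\chi=1$, two coefficients of this form are small near $r=1$, but only one is small away from $r=1$. This is what will confine the solution.

Let $E(U)=\int_Ke(U)\,dy$, with bilinear form $E(\cdot,\cdot)$, and let $\mathcal H$ be the completion of $C_c^\infty(K)$ in the norm $E^{1/2}$. Functions vanishing near the origin are dense in $\mathcal H$, since $n\ge3$. It is enough to find a bounded positive $U\in\mathcal H$ such that
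\begin{equation}\label{red-eq}
E(U,\psi)=\int_KU^p\psi\quad\mbox{for all }\psi\in C_c^\infty(K).
\end{equation}
Indeed, $(y,z)\mapsto(R_{-z}y,z)$ is a volume preserving diffeomorphism which maps $\C$ onto itself, so $\zeta u\in H_0^1(\C)$ for $\zeta\in C_c^\infty(\R^N)$. Write a test function as $\varphi(y,z)=\psi(R_{-z}y,z)$. In the new variables, $\nabla u\cdot a\cdot\nabla\varphi$ is the integrand of $E(U,\psi(\cdot,z))$ plus the product of $\psi_z$ with a function independent of $z$. The second term vanishes on integration in $z$, so $u$ solves \eqref{*}.

\begin{lemma}\label{barrier}
There are $c_0>0$ and a smooth function $\Phi>0$ on $\overline\Sigma$, independent of $\epsilon$ and $\theta$, such that for small $\epsilon$ the function $\phi=r^{-\alpha}\Phi$ satisfies $\mathcal L\phi\ge c_0r^{-2}\phi$. Moreover,
\begin{equation}\label{hardy}
E(W)\ge c_0\int_Kr^{-2}W^2\quad\mbox{for all }W\in\mathcal H.
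\end{equation}
\end{lemma}

\begin{proof}
By \eqref{range}, $\ell:=\alpha(\alpha+2-n)<\gamma(\gamma+n-2)$. Hence $-\Delta_\omega-\ell\sigma(1-\chi)$ has a positive principal eigenvalue on $\Sigma$: for $K=\R^n$ because $\ell<0$, and otherwise by \eqref{sigma}. Let $\Phi$ be the unique solution of
$$-\Delta_\omega\Phi-\ell\sigma(1-\chi)\Phi=1\quad\mbox{in }\Sigma,\qquad\Phi=1\quad\mbox{on }\partial\Sigma.$$
It is positive on $\overline\Sigma$ and independent of $\theta$, and $\mathcal L\phi=r^{-\alpha-2}(1-\ell\epsilon^2\chi\Phi)$. So we can take $c_0=(2\max\Phi)^{-1}$. Since $\phi_\theta=0$, we have $E(\phi,\psi)=\int\psi\mathcal L\phi$ for $\psi\in C_c^\infty(K\setminus\{0\})$. The choice $\psi=W^2/\phi$ and the Cauchy--Schwarz inequality give \eqref{hardy} on a dense set.
\end{proof}

\paragraph{The penalized problem.}
We use the penalization of del Pino and Felmer \cite{dPF}, with a Hardy weight as in Moroz and Van Schaftingen \cite{MVS}. Fix $\lambda>0$ such that $p\lambda<c_0$ and $\lambda/c_0\le\frac12-\frac1{p+1}$. Let $D=K\cap\{\frac12<r<2\}$, and put
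$$g(y,t)=\begin{cases}(t^+)^p,&y\in D,\\ \min\{(t^+)^p,\lambda r^{-2}t^+\},&y\in K\setminus D.\end{cases}$$

\begin{lemma}\label{MP}
For small $\epsilon$ there is a positive $U\in\mathcal H$, bounded on bounded sets, such that $E(U,\psi)=\int g(y,U)\psi$ for all $\psi\in\mathcal H$, and $E(U)\le C\epsilon^2$.
\end{lemma}

\begin{proof}
The functional $J(W)=\frac12E(W)-\int_K\int_0^{W}g(y,t)\,dt\,dy$ is $C^1$ on $\mathcal H$. By \eqref{hardy} and the Sobolev inequality, it has a positive infimum on small spheres centred at $0$. By \eqref{hardy} and the choice of $\lambda$,
\begin{equation}\label{AR}
J(W)-\frac{J'(W)W}{p+1}\ge\frac12\Big(\frac12-\frac1{p+1}\Big)E(W).
\end{equation}
Thus a Palais--Smale sequence $(W_i)$ is bounded. By \eqref{range} we may assume that it converges in $L^{p+1}(D)$. Outside $D$ the function $g(y,\cdot)$ has Lipschitz constant at most $p\lambda r^{-2}$, so
$$E(W_i-W_j)\le\frac{p\lambda}{c_0}E(W_i-W_j)+o(1).$$
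Hence the Palais--Smale condition holds.

Take a nonzero $0\le\psi_0\in C_c^\infty((-1,1)^2\times B)$ and set $\psi=\psi_0\big(\frac{r-1}\epsilon,\frac\theta\epsilon,\xi\big)$. By \eqref{reduced}, $e(\psi)\le C$. Therefore $E(\psi)\le C\epsilon^2$ and $\int\psi^{p+1}\ge c\epsilon^2$, and so
$$J(t\psi)\le\epsilon^2(Ct^2-ct^{p+1})\quad\mbox{for }t\ge0.$$
The mountain pass theorem gives a critical point $U\ne0$ with $J(U)\le C\epsilon^2$, and \eqref{AR} gives the bound on $E(U)$. Testing with the negative part of $U$ shows that $U\ge0$, and then $U>0$ by the weak Harnack inequality. Since $g(y,U)\le U^p$, boundedness on bounded sets follows from \eqref{range} and Lemma \ref{moser} in dimension $n$, as in Section 2.
\end{proof}

\begin{lemma}\label{small}
For small $\epsilon$ one has $U\le C\epsilon^{1/2}$ near the spheres $r=\frac12$ and $r=2$.
\end{lemma}

\begin{proof}
Let $S=\{\frac14<r<\frac34\}\cup\{\frac32<r<3\}$. On $S$ we have $|r^{-1}-1|\ge\frac13$, and hence
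$$e(W)\ge c\big(\epsilon^2W_r^2+|\nabla_\omega W|^2\big).$$
In this proof $\|\cdot\|_q$ denotes the $L^q$ norm with respect to the measure $\epsilon^{-1}dy$. Substitute $r=\epsilon t$ in the Sobolev inequality for $H^1(\R\times S^{n-1})$, and use \eqref{hardy} for the zero order term. This gives
\begin{equation}\label{sob}
\|W\|_2^2+\|W\|_{2^*}^2\le C\epsilon^{-1}E(W)\quad\mbox{for $W\in\mathcal H$ supported in $S$.}
\end{equation}
Fix a radial neighbourhood $S'\Subset S$ of the two spheres. A radial function $\eta$ satisfies $e(\eta)\le C|\eta'|^2$. Applying \eqref{sob} to a radial cut--off of $U$, and using \eqref{hardy} and Lemma \ref{MP}, we get
\begin{equation}\label{start}
\|U1_{S'}\|_2+\|U1_{S'}\|_{2^*}\le C\epsilon^{1/2}.
\end{equation}

Now let $\eta\ge0$ be radial and supported in $S'$, and let $k\ge1$. Testing with $\eta^2U^{2k-1}$ yields
$$E(\eta U^k)\le k\int U^{p-1}(\eta U^k)^2+C\int|\eta'|^2U^{2k}.$$
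By \eqref{start}, $\|U^{p-1}1_{S'}\|_q\le1$ for $q=2^*/(p-1)$, and $\vartheta:=\frac n{2q}<1$ by \eqref{range}. So \eqref{sob} and H\"older's inequality give
$$\|\eta U^k\|_{2^*}^2\le Ck\|\eta U^k\|_{2^*}^{2\vartheta}\|\eta U^k\|_2^{2-2\vartheta}+C\|\eta'U^k\|_2^2.$$
By Young's inequality,
$$\|\eta U^k\|_{2^*}^2\le Ck^{1/(1-\vartheta)}\|(\eta+|\eta'|)U^k\|_2^2.$$
We iterate this with $k=(2^*/2)^j$, $j\ge0$, and nested radial cut--offs satisfying $|\eta_j'|\le C2^j$. The result is that near the two spheres $U\le C\|U1_{S'}\|_2\le C\epsilon^{1/2}$.
\end{proof}

\paragraph{Proof of Theorem \ref{example}.}
Fix $\tau>0$ with $(\tau\max\Phi)^{p-1}\le\lambda$. By Lemma \ref{small} we can fix $\epsilon$ so small that $U<\tau\phi$ near the spheres $r=\frac12$ and $r=2$. Put $W=(U-\tau\phi)^+1_{K\setminus D}$. Let $\eta_j$ be a radial cut--off equal to $1$ for $\frac1j\le r\le j$, supported in $\frac1{2j}\le r\le2j$, with $|\eta_j'|\le C/r$. We test the equation for $U$ and the inequality for $\phi$ with $\eta_j^2W$, and obtain
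$$E(\eta_jW)\le\lambda\int r^{-2}(\eta_jW)^2+C\int|\eta_j'|^2U^2.$$
The last integral tends to zero, since $\int r^{-2}U^2<\infty$. As $\lambda<c_0$, \eqref{hardy} shows that $W=0$.

Thus $U\le\tau\phi$ outside $D$. In particular $U$ is bounded. Moreover $U^{p-1}\le\lambda r^{-2}$ outside $D$, so $g(y,U)=U^p$ everywhere and \eqref{red-eq} holds.
\qed

\section{Proof of Theorems \ref{liouville} and \ref{main}}

Assume the hypotheses of Theorem \ref{liouville}, and let $u$ be a positive solution. Set
$$F(\rho)=\int_{B_\rho}u^{p+1},\qquad\mu(\rho,\rho')=\int_{\rho<|x|<\rho'}u^p\delta^\gamma.$$
The main step is to show that a large energy must double across a very thin annulus. Let $L=10C_0$, where $C_0$ is from Lemma \ref{mass}.

\begin{proposition}\label{key}
There is $T_0$, independent of $u$, with the following property. Let
$$T\ge T_0,\qquad2\le\rho\le3,\qquad(\log T)^{-8/7}\le d\le\tfrac1{10}.$$
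If $F(\rho+5d)\le T$ and $\mu(\rho,\rho+5d)\le Ld$, then $F(\rho)\le T/2$.
\end{proposition}

Like all constants in this section, $T_0$ is the same for all the rescaled solutions $u_R$. We prepare the proof by two lemmas.

\paragraph{The cut--off function.}
Let $T,\rho,d$ satisfy the assumptions of the proposition. Consider the annuli
$$A=\{\rho+2d<|x|<\rho+3d\},\quad A'=\{\rho+d<|x|<\rho+4d\},\quad A''=\{\rho<|x|<\rho+5d\}.$$
For $0<h\le d/(4\sqrt N)$, let $\Q$ be the family of closed cubes of the grid $h\mathbb Z^N$ which meet $\overline{A'}$. Then $3Q\subset A''$ for $Q\in\Q$. A {\em chain} of length $k$ is a sequence of $k$ distinct grid cubes, each of which touches the next. We put
$$k_*=\frac d{\sqrt N\,h},\qquad b=\frac12+\frac1{p+1}<1.$$

\begin{lemma}\label{cut}
{\sf (Cut--off Lemma)}
Suppose that some cubes of $\Q$ are called good, and that $u\le M$ on $2Q$ for each good $Q$. Suppose that every chain in $\Q$ of length $k\ge k_*$ contains at least $k/4$ good cubes. Then
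$$F(\rho)\le\frac{CM}d\int_{A'}u^p+\frac{CT^b}{d^3}.$$
\end{lemma}

\begin{proof}
Let $S$ be the union of the cubes $2Q$ with $Q$ good. Define $\ell(x)$ as the infimum, over polygonal paths from $\overline B_{\rho+2d}$ to $x$, of the length of the part of the path which lies in $S$. The function $\ell$ is $1$--Lipschitz, vanishes on $B_{\rho+2d}$, and is locally constant outside $S$.

If $|x|\ge\rho+3d$, each such path has a portion in $\overline A$ joining the two boundary spheres. The cubes met by this portion include a chain of length at least $k_*$, and hence at least $k_*/4$ good cubes. For each of them the path has length at least $h/2$ inside $2Q$. The cubes $2Q$ have bounded overlap, so $\ell(x)\ge c_1d$ with $c_1=c_1(N)>0$.

Put $\eta=(1-\ell/(c_1d))^+$. Then $\eta=1$ on $B_\rho$, $\eta$ has compact support, $|\nabla\eta|\le C/d$, and $\nabla\eta=0$ almost everywhere outside $A\cap S$. The coefficient on the left in Lemma \ref{poho} is positive by our first assumption on $p$. Therefore
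\begin{equation}\label{flux}
F(\rho)\le\frac Cd\int_{A\cap\{u\le M\}}\big(|\nabla u|^2+u^{p+1}+u^2\big).
\end{equation}
By the H\"older and Caccioppoli inequalities,
$$\int_{A''}u^2\le CT^{2/(p+1)}\le CT^b,\qquad\int_{A'}|\nabla u|^2\le C\int_{A''}(u^{p+1}+d^{-2}u^2)\le Cd^{-2}T.$$
Let $\zeta$ be a cut--off equal to $1$ on $A$ and to $0$ outside $A'$, with $|\nabla\zeta|\le1/d$. Testing \eqref{*} with $\zeta\min\{u,M\}$ gives
$$\int_{A\cap\{u\le M\}}|\nabla u|^2\le CM\int_{A'}u^p+\frac Cd\int_{A'}u|\nabla u|\le CM\int_{A'}u^p+\frac{CT^b}{d^2}.$$
Since $u^{p+1}\le Mu^p$ on $\{u\le M\}$, the lemma follows from \eqref{flux}.
\end{proof}

\paragraph{Absence of heavy chains.}
The next lemma is needed only in the limiting case. Its first step, inequality \eqref{KV}, is of the type studied by Kalton and Verbitsky \cite{KV}; we give a direct proof.

\begin{lemma}\label{chain}
{\sf (Chain Lemma)}
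Let $\C=\R^N$ and $p=\frac{N-1}{N-3}$. There is $C_1=C_1(N,\nu)$ with the following property. If $\varepsilon>0$ and, in a chain of $k$ cubes of side $h$, at least $k/2$ cubes satisfy $\int_{3Q}u^p>\varepsilon h$, then
$$\varepsilon^{p-1}\log k\le C_1.$$
\end{lemma}

\begin{proof}
Since $\alpha p=N-1$, passing to $u_h$ reduces the claim to $h=1$.

Let $0\le f\le u^p$ have compact support, and let $w(x)=\int G(x,y)f(y)\,dy$. We first show that
\begin{equation}\label{KV}
\int w^p\le\frac p{p-1}\int f.
\end{equation}
Let $w_R\in H^1_0(B_R)$ solve $-\grad{a}w_R=f$. By comparison $0\le w_R\le u$, so $v=w_R/u\in H^1_0(B_R)$ takes values in $[0,1]$. For $\tau>0$ put $\psi(t)=(t+\tau)^{p-1}-\tau^{p-1}$ and $\Psi(t)=\int_0^ts\psi'(s)\,ds$. Since $\nabla w_R=v\nabla u+u\nabla v$,
$$\int f\psi(v)=\int\psi'(v)\nabla w_R\cdot a\cdot\nabla v\ge\int\nabla u\cdot a\cdot\nabla\Psi(v)=\int u^p\Psi(v).$$
As $\tau\to0$ this becomes $\frac{p-1}p\int w_R^p\le\int fv^{p-1}\le\int f$. Letting $R\to\infty$ gives \eqref{KV}.

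Now let $Q_1,\dots,Q_k$ be the chain. If $\int_{3Q_i}u^p>\varepsilon$, put
$$f_i=3^{-N}\varepsilon\,\frac{u^p1_{3Q_i}}{\int_{3Q_i}u^p},$$
and otherwise put $f_i=0$. Then $f=\sum f_i\le u^p$ almost everywhere, and $I:=\int f\ge c\varepsilon k$.

Let $\Lambda=10\sqrt N$, and write $P_jf(x)$ for the integral of $f$ over the ball of radius $\Lambda2^j$ centred at $x$. The bound $G(x,y)\ge c|x-y|^{2-N}$ from \cite{LSW} implies $w\ge c\sum_{j\ge0}2^{j(2-N)}P_jf$. Hence
\begin{equation}\label{wolff}
\int w^p\ge c\sum_{j\ge0}2^{j(2-N)p}\int(P_jf)^p.
\end{equation}
Fix $j$ with $2^j\le k$. Split the chain into at most $2k/2^j$ blocks, each consisting of at most $2^j$ consecutive cubes. Let $f^{(l)}$ be the sum of the $f_i$ over the $l$-th block, and let $I_l=\int f^{(l)}$. The support of $f^{(l)}$ has diameter at most $3\sqrt N\,2^j$, so $P_jf^{(l)}=I_l$ on some ball of radius $2^j$. Using superadditivity of $t\mapsto t^p$ and then Jensen's inequality, we get
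$$\int(P_jf)^p\ge\sum_l\int(P_jf^{(l)})^p\ge c2^{jN}\sum_lI_l^p\ge c2^{j(N+p-1)}k^{1-p}I^p.$$
Since $(2-N)p+N+p-1=0$, each such $j$ contributes at least $ck^{1-p}I^p$ to \eqref{wolff}. Together with \eqref{KV} this gives $(I/k)^{p-1}\log k\le C$, and the lemma follows.
\end{proof}

\paragraph{Proof of Proposition \ref{key}.}
There are two cases. In both, $h$ will be a negative power of $T$ up to logarithmic factors. So the requirement $h\le d/(4\sqrt N)$ holds for large $T$.
\medskip

\noindent{\it Strict case $\alpha>N-3+\gamma$.}
Put $\beta=m-N+1$. The assumption means that $\alpha+\gamma<\beta$. Define $h$ by
$$3^NTh^{m-N}=k_*/4,\qquad\mbox{that is,}\qquad h=(cd/T)^{1/\beta}.$$
Call $Q\in\Q$ good if $\int_{3Q}u^{p+1}\le h^{N-m}$. There are at most $3^NTh^{m-N}=k_*/4$ other cubes. On a good cube Lemma \ref{moser} applies with $V=u^{p-1}$ and $s=m/2$. With $q=p+1$ it gives $u\le M:=Ch^{-\alpha}$ on $2Q$. So Lemma \ref{cut} applies, and it remains to estimate $\int_{A'}u^p$.

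Fix $\tau>0$ with $\alpha+\gamma(1+\tau)<\beta$. We claim that
\begin{equation}\label{unweighted}
\int_{A'}u^p\le Ch^{-\gamma(1+\tau)}+CTh^{\alpha+\tau/(p+1)}.
\end{equation}
For $\C=\R^N$ this follows from Lemma \ref{mass}. In a Lipschitz cone we have
\begin{equation}\label{lip}
|\{x\in3Q\cap\C:\delta(x)\le th\}|\le Cth^N\qquad(Q\in\Q,\ t>0).
\end{equation}
We cover $A'$ by three sets.

The first is the set where $\delta>h^{1+\tau}$. By Lemma \ref{mass} it contributes at most $C_0h^{-\gamma(1+\tau)}$.

The second consists of the points of $\C$ with $\delta\le h^{1+\tau}$ in the cubes which are not good. By \eqref{lip} its measure is at most $CTh^{m+\tau}$. By H\"older's inequality it contributes at most $CTh^{\alpha+\tau/(p+1)}$.

The third is the union of the good cubes. By \eqref{lip}, $h^{-N}\int_{3Q\cap\C}\delta^{-1/2}\le Ch^{-1/2}$. For a good cube, Lemma \ref{moser} with $q=p/(1+2\gamma)$ and H\"older's inequality give
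$$\sup_Qu^p\le C\Big(h^{-N}\int_{3Q}u^p\delta^\gamma\Big)\Big(h^{-N}\int_{3Q\cap\C}\delta^{-1/2}\Big)^{2\gamma}\le Ch^{-N-\gamma}\int_{3Q}u^p\delta^\gamma.$$
Summing and using Lemma \ref{mass}, we see that this set contributes at most $Ch^{-\gamma}$. This proves \eqref{unweighted}.

Lemma \ref{cut} now gives
$$F(\rho)\le\frac Cd\Big(h^{-\alpha-\gamma(1+\tau)}+Th^{\tau/(p+1)}\Big)+\frac{CT^b}{d^3}\le\frac{CT^{b'}}{d^3}$$
for some $b'<1$. Since $d\ge(\log T)^{-8/7}$, this is at most $T/2$ for large $T$.
\medskip

\noindent{\it Limiting case $\C=\R^N$, $\alpha=N-3$.}
Since $p<p_S$, we have $N\ge5$. Thus $\alpha\ge2$, $p\le2$ and $m-N=\alpha-1$. Put $\varepsilon=4\alpha C_1/\log T$, and define $h$ by
$$3^NT\varepsilon^{2/3}h^{m-N}=k_*/4,\qquad\mbox{that is,}\qquad h^{-\alpha}=CT\varepsilon^{2/3}/d.$$
For large $T$ we have $\varepsilon\le1$ and $k_*\ge T^{1/(2\alpha)}$. Call $Q\in\Q$ good if
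\begin{equation}\label{good}
\int_{3Q}u^p\le\varepsilon h\qquad\mbox{and}\qquad\int_{3Q}u^{p+1}\le\varepsilon^{-2/3}h^{N-m}.
\end{equation}
Consider a chain in $\Q$ of length $k\ge k_*$. Then $\varepsilon^{p-1}\log k\ge\varepsilon\log k\ge2C_1$. By Lemma \ref{chain}, fewer than $k/2$ of its cubes violate the first inequality in \eqref{good}. At most $k_*/4$ cubes of $\Q$ violate the second. So the chain contains at least $k/4$ good cubes.

Let $Q$ be good, and define $s$ by $(p-1)s=p+\frac35$. Then $2s=N-1+\frac35\alpha>N$. By H\"older's inequality,
$$\int_{3Q}u^{(p-1)s}\le(\varepsilon h)^{2/5}\big(\varepsilon^{-2/3}h^{1-\alpha}\big)^{3/5}=h^{N-2s}.$$
Lemma \ref{moser} with $q=p$ therefore gives
$$\sup_{2Q}u\le C(\varepsilon h^{1-N})^{1/p}\le C\varepsilon^{1/2}h^{-\alpha}=\frac{CT\varepsilon^{7/6}}d=:M.$$
By assumption $\int_{A'}u^p\le Ld$. Hence Lemma \ref{cut} yields
$$F(\rho)\le\frac{CT\varepsilon^{7/6}}d+\frac{CT^b}{d^3}\le CT(\log T)^{-1/42}+CT^b(\log T)^{24/7}.$$
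For large $T$ this is at most $T/2$.
\qed

\paragraph{Proof of Theorem \ref{liouville}.}
Put $t_j=(\log2^j)^{-8/7}$. Fix $j_0$ such that $2^{j_0}\ge T_0$ and $\sum_{j\ge j_0}t_j\le\frac1{10}$. We define radii $\rho_j$, $j\ge j_0$, starting from $\rho_{j_0}=2$. Given $\rho_j\le3$, let $d_j$ be the least $d\ge t_j$ for which $\mu(\rho_j,\rho_j+5d)\le Ld$, and put $\rho_{j+1}=\rho_j+5d_j$. By Lemma \ref{mass} the value $d=\frac1{10}$ is admissible, so $d_j\le\frac1{10}$. By continuity, either $d_j=t_j$ or $Ld_j=\mu(\rho_j,\rho_{j+1})$. Consequently
$$\rho_{j+1}\le2+5\Big(\frac1{10}+\frac{C_0}L\Big)=3,$$
and the construction continues indefinitely.

By Proposition \ref{key} with $T=2^j$, the inequality $F(\rho_j)>2^{j-1}$ implies $F(\rho_{j+1})>2^j$. Since $F(3)<\infty$, it follows that $F(2)\le2^{j_0-1}$. The same bound holds for every $u_R$, that is,
$$R^{m-N}\int_{B_{2R}}u^{p+1}\le2^{j_0-1}\quad\mbox{for all }R>0.$$
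Since $m>N$, letting $R\to\infty$ gives $u\equiv0$, a contradiction.
\qed

\paragraph{Proof of Theorem \ref{main}.}
Theorem \ref{liouville} with $\kappa=\gamma=0$ shows that $(ii)$ implies $(i)$. Suppose that $(ii)$ fails. If $p\ge p_S$, there is a bounded positive radial solution for $a=I$. Otherwise $N\ge5$ and $\frac{N-1}{N-3}<p<p_S$, and Theorem \ref{example} provides a scale invariant matrix with a bounded positive solution.
\qed

\paragraph{Concluding remarks.}
The number $1+\frac2{N-3+\gamma}$ is the supersolution exponent of \cite{BL,KLM} for a cone of dimension $N-1$ whose minimal solution decays like $r^{3-N-\gamma}$. This explains its role. A solution concentrated along a curve has to decay in the $N-1$ transversal directions, and the theory of supersolutions decides whether it can do so.

In $\R^N$, the restriction of the matrix \eqref{matrix} to $S^{N-1}$ is smooth except at two points, and the matrix equals $I$ where $\chi=0$. By Theorem \ref{model}, for $p<p_S$ some coupling between the radial and the angular derivatives is necessary in any such example.

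Our results are not complete in proper cones. They leave open the equality case $(N-3+\gamma)(p-1)=2$. They also do not decide whether the second condition in Theorem \ref{liouville} is needed when $N=3$, or in a cone whose closure contains no line.

\end{document}
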